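\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RR}{\mathbb R}
\newcommand{\Xmu}{\mathfrak X_\mu}
\newcommand{\Harm}{\mathcal H}
\newcommand{\Forces}{\mathcal F}
\newcommand{\Lie}{\mathcal L}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\title{Recovering a Riemannian manifold by stirring an ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An ideal incompressible fluid fills an unknown compact Riemannian manifold, possibly with boundary.
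We apply forces in one small open set and record the velocity, at a single time, in another.
We prove that these measurements determine the manifold up to isometry, the conserved volume up to a constant factor, and the initial velocity of the fluid.
The result holds for arbitrary smooth geometry in every dimension $n\geq2$, and the two sets may be disjoint.
It cannot be obtained by expanding about the state of rest, to any order, because small forces do not detect a conformal factor.
The proof uses large exact solutions of the Euler equations, irrotational away from the source, to carry small eddies through the unknown region.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The motion of an ideal incompressible fluid is governed by the geometry of the space that it fills.
Arnold~\cite{Ar} made this precise through the kinetic energy metric on the volume-preserving diffeomorphisms of a Riemannian manifold, and Ebin and Marsden~\cite{EM} built an existence theory on his description.
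In both works the manifold is given and the motion is sought.

The inverse problem starts from the motion.
For evolution equations it is usually solved by probing the unknown region with waves or with diffusion.
An ideal incompressible fluid at rest supports neither.
Its linear response to a force is instantaneous and elliptic, and the vorticity created by a small force stays close to where it was made.
Can one nevertheless recover the manifold by stirring the fluid in one place and watching it in another?

We show that one can, without any assumption on the curvature, the topology, or the position of the two places.
The question lies between several areas.

\textbf{Inverse problems for fluids:}
The closest earlier result is due to Kian, Oksanen and Zhao~\cite{KOZ}.
They recover a compact manifold with boundary from the local source-to-final-value map of the Navier--Stokes equations.
Their proof linearizes to the Stokes system and passes, through its spectral representation, to an auxiliary hyperbolic problem; it therefore depends on viscosity.
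Uhlmann, Yi and Zhai~\cite{UYZ} study the compressible Euler equations, where acoustic waves are available.
For incompressible ideal fluids there are results on detecting an immersed body~\cite{CMM} or a sea bed~\cite{LR} in Euclidean space.
To our knowledge, the determination of the manifold from the incompressible Euler equations has remained open.

\textbf{The Calder\'on problem:}
The linear response of the fluid is an interior version of the data in the anisotropic Calder\'on problem.
Lassas and Uhlmann~\cite{LU} solved that problem for real-analytic manifolds and, up to a conformal factor, for smooth surfaces.
A recent preprint~\cite{OAI} proves uniqueness for smooth metrics in dimension $n\geq3$, with inputs and observations on the same boundary patch.
If $n\geq3$, the conserved volume is the Riemannian one, and source and receiver coincide, then one can expect to derive the geometric part of our theorem from that result.
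For surfaces, and for an unknown volume in any dimension, the linear data are insufficient (Proposition~\ref{pro:small}).
We use no uniqueness theorem for the Calder\'on problem.
We do use jets of harmonic functions to identify a metric, as in the Poisson embedding method of Lassas, Liimatainen and Salo~\cite{LLS}.

\textbf{Nonlinearity and disjoint data:}
Linear problems with disjoint source and receiver sets can fail to have unique solutions~\cite{DKN,Yl}.
Kurylev, Lassas and Uhlmann~\cite{KLU} showed that higher-order linearization can make nonlinear inverse problems more tractable than linear ones; see~\cite{FLO} for disjoint data.
Our first step is a second-order linearization.
The remaining steps cannot be of this kind, since all derivatives of our measurement map at the state of rest may coincide for non-isometric manifolds.

\textbf{Control theory:}
We replace the state of rest by potential flows, driven so fast that the initial motion becomes negligible.
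This idea comes from the return method of Coron~\cite{Co}, used in three dimensions by Glass~\cite{Gl} and for steering fluid particles by Glass and Horsin~\cite{GH}.
Localized perturbations follow particle paths, as in the short-wave stability theory of~\cite{FV,LH}, and so they can serve as tracers.
To match the points of two manifolds we then adapt Sussmann's argument for the uniqueness of minimal realizations~\cite{Su}.

\subsection{Main results}

A \emph{container} is a triple $(M,g,\mu)$.
Here $M$ is a compact connected smooth manifold of dimension $n\geq2$, with interior $M^\circ$ and possibly empty boundary, $g$ is a smooth Riemannian metric, and $\mu$ is a smooth positive density.
The divergence is defined by $\Lie_X\mu=(\divv X)\mu$, and $\Xmu(M)$ is the space of smooth divergence-free vector fields tangent to $\partial M$.
The Euler equations are
\begin{equation}\label{eq:euler}
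\left\{
\begin{aligned}
&u_t+\nabla_uu+\nabla p=f^\sharp,\\
&u(t)\in\Xmu(M),\qquad u(0)=u_0 .
\end{aligned}
\right.
\end{equation}
The force $f$ is a time-dependent one-form, so it can be prescribed without knowing the metric.

\begin{example}
For $\mu=\vol_g$ these are the usual incompressible Euler equations with impermeable walls.
\end{example}

\begin{example}
For $n=2$ and $\mu=b\,\vol_g$ they are the lake equations~\cite{CHL} for a basin of depth $b>0$.
Recovering $\mu$ then means recovering the bottom topography.
\end{example}

\begin{example}
For $n=3$ and $\mu=\bar\rho\,\vol_g$ they are the homentropic anelastic equations with background density $\bar\rho>0$.
\end{example}

Fix $T>0$ and non-empty open sets $U,V\subset M^\circ$, called the \emph{source} and the \emph{receiver}.
Suppose that the solution with $f=0$ is smooth on $[0,T]$; this holds if $u_0=0$ or if $T$ is small.
The measurement map is
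\[
\Lambda f=u(T)|_V .
\]
Its domain consists of the smooth forces with compact support in $(0,T)\times U$ for which \eqref{eq:euler} has a smooth solution on $[0,T]$.

\begin{maintheorem}
For $j=1,2$, let $(M_j,g_j,\mu_j)$ be a container, and let $u_{0,j}$ be an initial velocity whose unforced solution is smooth on $[0,T]$.
Let $U$ and $V$ be non-empty open sets whose union is a common open submanifold of $M_1^\circ$ and $M_2^\circ$.
Suppose that $\Lambda_1f=\Lambda_2f$ for every $f$ in the domain of both maps.

Then there are a diffeomorphism $J\colon M_1\to M_2$, equal to the identity on $U\cup V$, and a constant $c>0$ such that
\[
J^*g_2=g_1,\qquad J^*\mu_2=c\,\mu_1,\qquad J_*u_{0,1}=u_{0,2}.
\]
\end{maintheorem}

The conclusion is optimal, because such a $J$ makes the two measurement maps equal.
The metrics and densities are not assumed to agree even on $U$ or $V$.
No global regularity of the Euler equations is needed: every solution that we use is explicit or a small perturbation of an explicit one.

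Section~\ref{sec:container} recovers the container and Section~\ref{sec:velocity} the initial velocity.
The appendices contain the facts that we need about harmonic functions and about the linearized equations.

\section{Recovery of the container}\label{sec:container}

\subsection{Background on the Euler equations}

Write $\Delta=\divv\nabla$, and let $\nu$ be the outer unit normal.
The Leray projection of a one-form $F$ is the unique field $PF\in\Xmu(M)$ that differs from $F^\sharp$ by a gradient.
It satisfies
\begin{equation}\label{eq:leray}
d(PF)^\flat=dF,\qquad \int_MF(PG)\,\mu=\int_MG(PF)\,\mu .
\end{equation}
Since $(\nabla_uu)^\flat=\iota_udu^\flat+\frac12d|u|^2$, the Euler equations take the form
\begin{equation}\label{eq:projected}
u_t=P\big(f-\iota_u\,du^\flat\big).
\end{equation}

\begin{theorem}[Ebin and Marsden]\label{thm:EM}
Let $u_0^\lambda\in\Xmu(M)$ and $f^\lambda$ be smooth in all variables, where $\lambda$ ranges over an open subset of $\RR^m$.
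Then \eqref{eq:euler} has a unique maximal smooth solution $u^\lambda$, forward and backward in time.
The set of $(\lambda,t)$ for which it is defined is open, and $u^\lambda(t,x)$ is smooth in $(\lambda,t,x)$.
\end{theorem}

For oriented $M$ and $\mu=\vol_g$ this follows from~\cite{EM}; see also~\cite[Ch.~17]{Ta}.
Indeed, the Lagrangian flow $\eta$ solves a smooth ordinary differential equation on the volume-preserving $H^s$ diffeomorphisms, for every $s>n/2+1$, and its existence interval does not depend on $s$.
The force contributes the term $(Pf^\lambda(t))\circ\eta$, which is smooth in $(\lambda,t,\eta)$.
Hence $\eta$ and $u=\eta_t\circ\eta^{-1}$ are smooth in $(\lambda,t,x)$.

The general case reduces to this one.
For non-orientable $M$ we pass to the orientation cover.
For $\mu=b\,\vol_g$ we use $M\times S^1$ with the metric $g+b^2d\theta^2$.
Its $O(2)$-invariant Euler flows are exactly the lifts of solutions of \eqref{eq:euler}, and invariance is preserved in time by uniqueness.

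By a \emph{ball} in an open set $O\subset M^\circ$ we mean the image of the open unit ball under a smooth embedding of the closed unit ball into $O$.
As $n\geq2$, removing finitely many disjoint closed balls or points from a connected open set leaves it connected.
For a ball $B$, let $\Omega^1_c(B)$ be the space of one-forms with compact support in $B$, and put
\[
\Harm(B)=\{h\in C^\infty(M)\mid \supp\Delta h\subset B,\ \partial_\nu h=0\}.
\]
Every $F\in\Omega_c^1(B)$ satisfies
\begin{equation}\label{eq:potential}
PF=F^\sharp+\nabla h,\qquad h\in\Harm(B),\qquad \Delta h=-\divv F^\sharp .
\end{equation}
Every $h\in\Harm(B)$ arises in this way, since a function in $C_c^\infty(B)$ with mean zero is the divergence of a field compactly supported in $B$.

\subsection{Reduction to a fluid at rest}

We now assume the hypotheses of the Main Theorem.
An index $j$ marks objects that belong to $M_j$.
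The hypotheses survive shrinking $U$ and $V$, so until the end of the proof we take them to be balls with disjoint closures.

Let $\Forces$ be the space of smooth time-dependent one-forms with compact support in $(0,1)\times U$.
Let $\bar u_j$ be the unforced solution with initial value $u_{0,j}$; by Theorem~\ref{thm:EM} it extends slightly beyond $T$.
For $f\in\Forces$ and small $|\eps|$, denote by $u_j^{\eps,f}$ the solution on $M_j$ with force $f$ and initial value $\eps\,\bar u_j(T-\eps)$.
Thus $u_j^{0,f}$ starts from rest.
We call $f$ \emph{admissible} if both $u_1^{0,f}$ and $u_2^{0,f}$ exist on $[0,1]$.

\begin{lemma}\label{lem:scaling}
If $f$ is admissible, then $u_1^{\eps,f}(1)=u_2^{\eps,f}(1)$ on $V$ for all sufficiently small $\eps\geq0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:EM} both solutions exist on $[0,1]$ for small $\eps$.
Let $\eps>0$ and $\tau=(t-T+\eps)/\eps$.
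Consider the field equal to $\bar u_j(t)$ for $t\leq T-\eps$ and to $\eps^{-1}u_j^{\eps,f}(\tau)$ for $T-\eps\leq t\leq T$.
It solves \eqref{eq:euler} with initial value $u_{0,j}$ and force $\eps^{-2}f(\tau)$.
It is smooth at $t=T-\eps$, because the force vanishes near that time.
The equality $\Lambda_1=\Lambda_2$ gives the claim for $\eps>0$, and continuity gives it for $\eps=0$.
\end{proof}

The case $\eps=0$ alone yields the geometric part of the Main Theorem.

\begin{theorem}[Recovery of the container]\label{thm:container}
There is an isometry $J\colon(M_1,g_1)\to(M_2,g_2)$, equal to the identity on $U\cup V$, such that $J^*\mu_2$ is a constant multiple of $\mu_1$.
\end{theorem}

The proof is completed in Section~\ref{sec:isometry}.
We fix a smooth function $a\colon[0,1]\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1/3,1]$.

\subsection{The source region}

To design large flows we must know the velocity where the force acts, although we cannot observe it there.
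The quadratic term of the equations supplies this information.

\begin{proposition}\label{pro:source}
After multiplying $\mu_2$ by a constant, we have $g_1=g_2$ and $\mu_1=\mu_2$ on $U$.
Moreover, $P_1F=P_2F$ on $U\cup V$ for every $F\in\Omega^1_c(U)$.
\end{proposition}

\begin{proof}
Unindexed gradients, divergences and Laplacians refer to $M_1$.

\emph{Step 1: second-order linearization.}
Let $F\in\Omega^1_c(U)$.
The force $\lambda a'(t)F$ is admissible for small $\lambda$.
By \eqref{eq:leray} and \eqref{eq:projected}, the corresponding solution from rest has the final value
\[
\lambda P_jF-\lambda^2\Big(\int_0^1a^2\,dt\Big)P_j\big(\iota_{P_jF}\,dF\big)+O(\lambda^3).
\]
Lemma~\ref{lem:scaling} therefore gives
\begin{equation}\label{eq:twoorders}
P_1F=P_2F,\qquad P_1\big(\iota_{P_1F}\,dF\big)=P_2\big(\iota_{P_2F}\,dF\big)\qquad\text{on }V.
\end{equation}
Put $Z_F=(P_1F-P_2F)|_U$.
The first identity also applies to the one-form $\iota_{P_2F}\,dF\in\Omega^1_c(U)$.
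The second one thus becomes $P_1(\iota_{Z_F}dF)=0$ on $V$.
By polarization, the one-form
\[
E=\iota_{Z_G}dF+\iota_{Z_F}dG
\]
satisfies $P_1E=0$ on $V$ for all $F,G\in\Omega^1_c(U)$.

Given $h\in\Harm_1(V)$, use \eqref{eq:potential} to choose $W\in\Omega^1_c(V)$ with $P_1W=\nabla h$ on $U$.
By \eqref{eq:leray} we have $\int E(P_1W)\,\mu_1=\int W(P_1E)\,\mu_1=0$, that is,
\begin{equation}\label{eq:polarized}
\int_UdF(Z_G,\nabla h)\,\mu_1+\int_UdG(Z_F,\nabla h)\,\mu_1=0\qquad\text{for all }h\in\Harm_1(V).
\end{equation}

\emph{Step 2: separation of supports.}
Let $B$ and $B'$ be balls in $U$ with disjoint closures, and take $F\in\Omega^1_c(B)$ and $G\in\Omega^1_c(B')$.
As functionals of $h$, the two integrals in \eqref{eq:polarized} are distributions supported in $B$ and in $B'$.
By Lemma~\ref{lem:consequences}(1), each of them vanishes on $\Harm_1(V)$.
We integrate the first one by parts, using $dF(X,Y)=X(F(Y))-Y(F(X))-F([X,Y])$ and $\Delta h=0$ on $U$.
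Since $F$ is arbitrary, we obtain
\[
[Z_G,\nabla h]+(\divv Z_G)\nabla h=0\qquad\text{on }B.
\]
Let $x\in B$.
By Lemma~\ref{lem:consequences}(2) we may choose $h$ with $dh(x)=0$ and with any trace-free Hessian $H$ at $x$.
The equation then reads $HZ_G(x)=0$.
As $n\geq2$, this forces $Z_G(x)=0$.
Varying $B$, we conclude that
\begin{equation}\label{eq:offsupport}
P_1G=P_2G\quad\text{on }O:=U\setminus\overline{B'}\qquad\text{for all }G\in\Omega^1_c(B').
\end{equation}

\emph{Step 3: the geometry of $U$.}
On the connected set $O$, the fields $P_1G$ are exactly the gradients $\nabla h$ with $h\in\Harm_1(B')$.
By \eqref{eq:offsupport} they are also $g_2$-gradients there, so Lemma~\ref{lem:rigidity} shows that $g_2$ is a constant multiple of $g_1$ on $O$.
They are also divergence-free for $\mu_2$.
Writing $\mu_2=e^\beta\mu_1$, we get $d\beta(\nabla h)=0$ on $O$ for all such $h$, and hence $d\beta=0$ by Lemma~\ref{lem:consequences}(2).
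The ball $B'$ is arbitrary and $U$ is connected.
After rescaling $\mu_2$, which does not change the equations, we therefore have
\[
g_2=\kappa g_1,\qquad \mu_2=\mu_1\qquad\text{on }U
\]
for a constant $\kappa>0$.

Let $G\in\Omega^1_c(B')$, and let $h_j$ be its potential in \eqref{eq:potential} on $M_j$.
With $\psi=h_2-h_1$ we have
\[
\kappa P_2G-P_1G=\nabla\psi\qquad\text{on }U.
\]
The left side is divergence-free, so $\psi$ is harmonic in $U$.
By \eqref{eq:offsupport}, $\nabla\psi=(\kappa-1)\nabla h_1$ on $O$.
After subtracting a constant, the function $(\kappa-1)h_1-\psi$ is thus supported in $\overline{B'}$.
Its Laplacian is $-(\kappa-1)\divv G^\sharp$.
Pairing this with any $\ell\in\Harm_1(V)$ gives
\[
(\kappa-1)\int_UG(\nabla\ell)\,\mu_1=0 .
\]
By Lemma~\ref{lem:consequences}(2) some $\ell$ is non-constant on $B'$, and $G$ is arbitrary.
Hence $\kappa=1$.

Now $\psi$ is harmonic in $U$ and constant on $O$, so it is constant on $U$ by the maximum principle.
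Thus $P_1G=P_2G$ on $U$.
A partition of unity extends this to all $G\in\Omega^1_c(U)$.
The equality on $V$ is part of \eqref{eq:twoorders}.
\end{proof}

We keep this normalization of $\mu_2$ from now on.

\subsection{Stirring protocols}

Let $F\in\Forces$, and define
\begin{equation}\label{eq:protocol}
v_j(t)=P_jF(t),\qquad f_F=F_t+\iota_{v_j}\,dF .
\end{equation}
By Proposition~\ref{pro:source}, the force $f_F$ does not depend on $j$.
It belongs to $\Forces$, and by \eqref{eq:leray} and \eqref{eq:projected} the field $v_j$ solves the Euler equations on $M_j$ from rest with this force.
So $f_F$ is admissible, however large $F$ is.
In this role we call $F$ a \emph{protocol}.

Let $\Phi_j^F$ be the time-one map of $v_j$.
It is a diffeomorphism of $M_j$ that preserves $\mu_j$ and $M_j^\circ$.
Protocols can be concatenated, as $2F(2t)+2G(2t-1)$, and reversed, as $-F(1-t)$.
Hence
\[
\mathcal G=\{(\Phi_1^F,\Phi_2^F)\mid F\in\Forces\}
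\]
is a group under composition.
For $G\in\Omega^1_c(U)$, the protocol $a'(t)G$ shows that $\mathcal G$ contains $(\exp P_1G,\exp P_2G)$, where $\exp$ denotes the time-one flow of a vector field.

\begin{lemma}\label{lem:transitive}
Let $j\in\{1,2\}$, let $B$ be a ball in $U$, and let $x,y\in M_j^\circ\setminus\overline B$.
Some protocol supported in $(0,1)\times B$ carries $x$ to $y$ along a trajectory that avoids $\overline B$.
In particular, $\mathcal G$ acts transitively on $M_j^\circ$.
\end{lemma}

\begin{proof}
Being joined by such a trajectory is an equivalence relation on the connected set $M_j^\circ\setminus\overline B$.
It suffices to show that its classes are open.
By \eqref{eq:potential} and Lemma~\ref{lem:consequences}(2), there are $G_1,\dots,G_n\in\Omega^1_c(B)$ such that the vectors $P_jG_i(x)$ form a basis of $T_xM_j$.
The map $s\mapsto\exp(\sum_is_iP_jG_i)(x)$ is a local diffeomorphism near $0\in\RR^n$, and for small $s$ the trajectory stays near $x$.
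So the class of $x$ contains a neighbourhood of $x$.
For the last claim, note that any two interior points lie outside the closure of some ball in $U$.
\end{proof}

The measurements are Eulerian and do not follow particles.
They still reveal which particles arrive at the receiver, and where.

\begin{proposition}\label{pro:tracer}
Let $(\Phi_1,\Phi_2)\in\mathcal G$ and $x\in U$.
If one of the points $\Phi_1(x)$ and $\Phi_2(x)$ lies in $V$, then so does the other, and they are equal.
\end{proposition}

\begin{proof}
Let $F$ be a protocol for $(\Phi_1,\Phi_2)$.
Replacing it by $2F(2t-1)$, we may assume that it vanishes for $t\leq1/2$.
Choose divergence-free fields $X_k$ in $U$ with $\|X_k\|_{L^2}=1$ whose supports shrink to $x$.
In a chart with $\mu_j=m\,dx$ one can take $m^{-1}(\partial_2\psi_k,-\partial_1\psi_k,0,\dots,0)$ for suitable bump functions $\psi_k$.
By Proposition~\ref{pro:source}, the same fields $X_k$ and one-forms $X_k^\flat$ serve for both containers.

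For fixed $k$, the force $f_F+\lambda a'(t)X_k^\flat$ is admissible for small $\lambda$.
Let $w_{j,k}$ be the $\lambda$-derivative at $\lambda=0$ of the corresponding solution from rest.
Then $w_{j,k}(t)=a(t)X_k$ for $t\leq1/2$.
On $[1/2,1]$ it solves the unforced linearized equations \eqref{eq:linearized} about $v_j$, with $w_{j,k}(1/2)=X_k$.
Lemma~\ref{lem:scaling} gives
\begin{equation}\label{eq:sameeddy}
w_{1,k}(1)=w_{2,k}(1)\qquad\text{on }V.
\end{equation}

By symmetry we may assume that $y=\Phi_1(x)\in V$.
Suppose that $\Phi_2(x)\neq y$.
Choose a ball $N$ in $V$ that contains $y$ and whose closure does not contain $\Phi_2(x)$.
Lemma~\ref{lem:concentration}, applied to each container, yields
\[
\liminf_{k\to\infty}\int_N|w_{1,k}(1)|_{g_1}^2\,\mu_1>0,\qquad
\lim_{k\to\infty}\int_N|w_{2,k}(1)|_{g_2}^2\,\mu_2=0 .
\]
The two metrics and the two densities are comparable on $\overline N$, so this contradicts \eqref{eq:sameeddy}.
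\end{proof}

\subsection{Construction of the isometry}\label{sec:isometry}

We pair two points if the same protocol carries the same source particle to them.

\begin{proof}[Proof of Theorem~\ref{thm:container}]
Let
\[
\Gamma=\{(\Phi_1(x),\Phi_2(x))\mid x\in U,\ (\Phi_1,\Phi_2)\in\mathcal G\}\subset M_1^\circ\times M_2^\circ .
\]
This set is invariant under $\mathcal G$, and by Lemma~\ref{lem:transitive} it projects onto both factors.
Suppose that $(y,z)$ and $(y,z')$ belong to $\Gamma$.
Choose $(\Psi_1,\Psi_2)\in\mathcal G$ with $\Psi_1(y)\in V$.
Proposition~\ref{pro:tracer} gives $\Psi_2(z)=\Psi_1(y)=\Psi_2(z')$, so $z=z'$.
The same argument applies with the factors exchanged.
Hence $\Gamma$ is the graph of a bijection $J\colon M_1^\circ\to M_2^\circ$, and
\begin{equation}\label{eq:conjugacy}
J\circ\Phi_1=\Phi_2\circ J\qquad\text{for all }(\Phi_1,\Phi_2)\in\mathcal G .
\end{equation}
The map $J$ is the identity on $U$ by construction, and on $V$ by Proposition~\ref{pro:tracer}.
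The open sets $\Phi_1(U)$ cover $M_1^\circ$, and on each of them $J=\Phi_2\circ\Phi_1^{-1}$.
Thus $J$ is a diffeomorphism.
It satisfies $J^*\mu_2=\mu_1$, because $\Phi_j$ preserves $\mu_j$ and the densities agree on $U$.

Fix a ball $B$ in $U$, and let $G\in\Omega^1_c(B)$.
Applying \eqref{eq:conjugacy} to $(\exp tP_1G,\exp tP_2G)$ and differentiating at $t=0$, we get $J_*P_1G=P_2G$.
Therefore
\[
(J^*g_2)(P_1G,\cdot)=J^*\big(g_2(P_2G,\cdot)\big),
\]
and the right side is closed on $M_1^\circ\setminus\overline B$.
By \eqref{eq:potential} and Lemma~\ref{lem:rigidity}, $J^*g_2$ is a constant multiple of $g_1$ on this set.
We already know that $J^*g_2=g_1$ on $U$.
So $J$ is an isometry of the interiors.

It remains to extend $J$ to the boundary.
The distance $r_j$ to $\partial M_j$ is the infimum of the lengths of curves from a given point that leave every compact subset of $M_j^\circ$.
Hence either both boundaries are empty, or both are non-empty and $r_2\circ J=r_1$.
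In the second case, for small $\delta>0$, the integral curves of $\nabla r_j$ identify the collar $\{r_j\leq\delta\}$ smoothly with $\{r_j=\delta\}\times[0,\delta]$.
In these coordinates $J$ is the product of a diffeomorphism and the identity of $(0,\delta]$.
It therefore extends to a diffeomorphism $M_1\to M_2$, and the identities for $g_j$ and $\mu_j$ extend by continuity.
\end{proof}

\subsection{Small forces}

The large flows in the proof cannot be avoided.
In the next statement $U$ and $V$ are arbitrary open subsets of $M^\circ$.

\begin{proposition}\label{pro:small}
Let $(M,g,\mu)$ be a container, and let $\kappa$ be a smooth positive function equal to $1$ on $U\cup V$.
Let $\Lambda$ and $\tilde\Lambda$ be the measurement maps of $(M,g,\mu)$ and $(M,\kappa g,\kappa\mu)$ with $u_0=0$.
For every smooth $f$ with compact support in $(0,T)\times U$, we have $\Lambda(\lambda f)=\tilde\Lambda(\lambda f)$ for all sufficiently small $|\lambda|$.
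\end{proposition}

\begin{proof}
Let $u$ be the solution on $(M,g,\mu)$ with force $\lambda f$, and put $\alpha=g(u,\cdot)$.
Then $\alpha_t+\iota_ud\alpha-\lambda f$ is exact, so $(\partial_t+\Lie_u)d\alpha=\lambda\,df$.
Thus $d\alpha$ is carried by the particles that have visited the support of $f$.
Since $u=O(\lambda)$ uniformly, $d\alpha$ is supported in $U$ on $[0,T]$ when $|\lambda|$ is small.

The field $\tilde u=u/\kappa$ is tangent to the boundary and divergence-free for $\kappa\mu$.
It satisfies $\kappa g(\tilde u,\cdot)=\alpha$ and $\iota_{\tilde u}d\alpha=\iota_ud\alpha$.
It is therefore the solution on $(M,\kappa g,\kappa\mu)$, and it equals $u$ on $V$.
\end{proof}

If $\kappa\geq1$ and $\kappa\not\equiv1$, the two metrics have different total volumes and are not isometric.
Yet all directional derivatives of $\Lambda$ and $\tilde\Lambda$ at $f=0$ agree.
For $n=2$ we have $\kappa\,\vol_g=\vol_{\kappa g}$, so this already happens for the standard Euler equations on surfaces.

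\subsection{Outlook}

Several questions are left open.
\begin{itemize}
\item Stability.
The protocols come from a qualitative Runge argument, and we have no modulus of continuity for the reconstruction.
\item Fewer measurements.
We use infinitely many forces.
It is not clear whether one well-chosen force, observed over a time interval, is enough.
\item Inhomogeneous fluids.
A variable mass density creates vorticity away from the source, so \eqref{eq:protocol} no longer gives exact solutions.
\end{itemize}

\section{Application: recovery of the initial velocity}\label{sec:velocity}

So far the initial motion was scaled away.
It reappears in the first-order term in $\eps$, and the same protocols bring its vorticity to the receiver.
Using Theorem~\ref{thm:container}, we identify the two containers and drop their indices.

\begin{theorem}\label{thm:velocity}
Under this identification, $u_{0,1}=u_{0,2}$.
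\end{theorem}

\begin{proof}
Let $F$ be a protocol and $v=PF$.
Both $u_1^{0,f_F}$ and $u_2^{0,f_F}$ equal $v$.
Hence the field
\[
z=\frac{\partial}{\partial\eps}\Big|_{\eps=0}\big(u_1^{\eps,f_F}-u_2^{\eps,f_F}\big)
\]
solves the linearization of \eqref{eq:projected} about $v$:
\begin{equation}\label{eq:z}
z_t=-P\big(\iota_v\,dz^\flat+\iota_z\,dF\big),\qquad z(0)=z_0:=\bar u_1(T)-\bar u_2(T).
\end{equation}
Lemma~\ref{lem:scaling} gives $z(1)=0$ on $V$.
The choice $F=0$ shows that $z_0=0$ on $V$.

Let $x\in M^\circ$, and choose a ball $B$ in $U$ with $x\notin\overline B$.
By Lemma~\ref{lem:transitive}, some protocol supported in $B$ carries $x$ into $V$ along a trajectory that avoids $\overline B$.
For this protocol, \eqref{eq:leray} and \eqref{eq:z} give
\[
(\partial_t+\Lie_v)\,dz^\flat=0\qquad\text{outside }\overline B .
\]
So $dz_0^\flat(x)$ is the pullback of $dz^\flat(1)$ at a point of $V$, and it vanishes.

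Thus $z_0^\flat$ is closed, and $z_0$ is locally the gradient of a harmonic function.
Since $z_0$ vanishes on $V$, unique continuation~\cite{Aro} gives $z_0=0$ on $M$.
Hence $\bar u_1(T)=\bar u_2(T)$, and backward uniqueness in Theorem~\ref{thm:EM} finishes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Theorems~\ref{thm:container} and~\ref{thm:velocity} give everything, except that $J$ is so far known to be the identity only on the balls $U$ and $V$.
Let $U_0$ and $V_0$ be the original sets.
Every non-empty open subset of $U_0$ contains a ball $U'$ whose closure is disjoint from that of some ball $V'$ in $V$.
The pair $(U',V')$ yields an isometry $J'$ that is the identity on $U'\cup V'$.
The isometries $J$ and $J'$ agree on $V'$, and hence everywhere.
So $J$ is the identity on a dense subset of $U_0$, and by continuity on all of $U_0$.
The same argument applies to $V_0$.
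\end{proof}

\appendix

\section{Harmonic functions with localized sources}

Let $(M,g,\mu)$ be a container and $B$ a ball in $M^\circ$.
We identify functions with distributions by means of $\mu$, so that $\Delta$ is formally self-adjoint.
We use Aronszajn's theorem~\cite{Aro} in the following form: a solution of $\Delta\phi=0$ on a connected open set vanishes identically if it vanishes on a non-empty open subset.
The first lemma is the classical duality argument behind Runge approximation.

\begin{lemma}\label{lem:runge}
Let $K\subset M^\circ\setminus\overline B$ be compact, with $M^\circ\setminus K$ connected.
If a distribution $\sigma$ supported in $K$ vanishes on $\Harm(B)$, then $\sigma=\Delta\phi$ for a distribution $\phi$ supported in $K$.
\end{lemma}

\begin{proof}
Constants belong to $\Harm(B)$, so $\sigma(1)=0$.
For $s\in C_c^\infty(M^\circ)$ with mean value $\bar s$, let $Rs$ be the solution with mean zero of $\Delta Rs=s-\bar s$ and $\partial_\nu Rs=0$.
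Then $\phi_0(s)=\sigma(Rs)$ defines a distribution on $M^\circ$.
For a test function $\psi$ we have $R\Delta\psi=\psi-\bar\psi$, and therefore $\Delta\phi_0=\sigma$.
In particular $\phi_0$ is smooth and harmonic outside $K$.

If $s\in C_c^\infty(B)$ has mean zero, then $Rs\in\Harm(B)$ and $\phi_0(s)=0$.
So $\phi_0$ equals a constant $c$ on $B$, and by unique continuation on all of $M^\circ\setminus K$.
Take $\phi=\phi_0-c$.
\end{proof}

\begin{lemma}\label{lem:consequences}
The space $\Harm(B)$ has the following properties.
\begin{enumerate}
\item Let $B_1$ and $B_2$ be balls such that $\overline B$, $\overline{B_1}$ and $\overline{B_2}$ are pairwise disjoint, and let $\sigma_i$ be a distribution supported in $\overline{B_i}$.
If $\sigma_1+\sigma_2$ vanishes on $\Harm(B)$, then so do $\sigma_1$ and $\sigma_2$.
\item Let $x\in M^\circ\setminus\overline B$.
Every covector at $x$ is $dh(x)$ for some $h\in\Harm(B)$.
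Every trace-free symmetric endomorphism of $T_xM$ is the Hessian at $x$ of some $h\in\Harm(B)$ with $dh(x)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:runge} with $K=\overline{B_1}\cup\overline{B_2}$.
The distribution $\phi$ splits as $\phi_1+\phi_2$, where $\phi_i$ is supported in $\overline{B_i}$ and $\sigma_i=\Delta\phi_i$.
Then $\sigma_i(h)=\phi_i(\Delta h)=0$ for $h\in\Harm(B)$.

For (2), consider a linear functional on the $2$-jets at $x$ that vanishes on $\Harm(B)$.
By Lemma~\ref{lem:runge} it equals $\Delta\phi$, with $\phi$ a finite combination of derivatives of $\delta_x$.
If $\phi\neq0$, the order of $\Delta\phi$ exceeds that of $\phi$ by two, so $\phi$ is a multiple of $\delta_x$.
Hence the $2$-jets of $\Harm(B)$ fill the hyperplane $\Delta h(x)=0$.
Both claims follow, because $\Delta h$ is the trace of the Hessian plus a term linear in $dh$.
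\end{proof}

\begin{lemma}\label{lem:rigidity}
Let $\tilde g$ be a Riemannian metric on a connected open set $O\subset M^\circ\setminus\overline B$.
If the one-form $\tilde g(\nabla h,\cdot)$ is closed on $O$ for every $h\in\Harm(B)$, then $\tilde g$ is a constant multiple of $g$.
\end{lemma}

\begin{proof}
Write $\tilde g=g(A\,\cdot,\cdot)$ with $A$ symmetric.
Let $x\in O$, and choose $h$ with $dh(x)=0$ and Hessian $H$ at $x$.
The covariant derivative of $\tilde g(\nabla h,\cdot)$ at $x$ is $(X,Y)\mapsto g(AHX,Y)$.
It is symmetric because the form is closed, so $AH=HA$.
By Lemma~\ref{lem:consequences}(2), $A(x)$ commutes with every trace-free symmetric endomorphism, and it is therefore scalar.
Thus $\tilde g=\kappa g$ for a function $\kappa$.
The hypothesis now reads $d\kappa\wedge dh=0$.
Since $dh(x)$ is arbitrary and $n\geq2$, we get $d\kappa=0$.
\end{proof}

\section{Concentration lemma}

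Let $v(t)\in\Xmu(M)$ be smooth for $t_0\leq t\leq t_1$, and let $\Phi$ be its flow from time $t_0$ to time $t_1$.
The linearized Euler equations about $v$ are
\begin{equation}\label{eq:linearized}
w_t+\nabla_vw+\nabla_wv+\nabla q=0,\qquad w(t)\in\Xmu(M).
\end{equation}
The pressure $q$ is nonlocal, but it depends compactly on $w$.
As a result, concentrated energy moves with the particles.

\begin{lemma}\label{lem:concentration}
Let $w_k$ be smooth solutions of \eqref{eq:linearized} such that $\|w_k(t_0)\|_{L^2}=1$ and the supports of $w_k(t_0)$ shrink to a point $x$.
Then, for every open neighbourhood $N$ of $\Phi(x)$,
\[
\lim_{k\to\infty}\int_{M\setminus N}|w_k(t_1)|^2\,\mu=0,\qquad
\liminf_{k\to\infty}\int_N|w_k(t_1)|^2\,\mu>0 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function with $\chi_t+d\chi(v)=0$.
Since $v$ and $w$ belong to $\Xmu(M)$, integration by parts gives
\begin{equation}\label{eq:localenergy}
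\frac12\frac{d}{dt}\int_M\chi|w|^2\,\mu=-\int_M\chi\,g(\nabla_wv,w)\,\mu+\int_Mq\,d\chi(w)\,\mu .
\end{equation}
With $\chi=1$ we obtain a constant $C$, depending only on $v$, such that
\begin{equation}\label{eq:twosided}
C^{-1}\|w(t_0)\|_{L^2}\leq\|w(t)\|_{L^2}\leq C\|w(t_0)\|_{L^2}.
\end{equation}
So $w(t_0)\mapsto w(t)$ extends to a bounded linear operator on the closed span of the $w_k(t_0)$ in $L^2$.
These initial values converge weakly to zero.
Hence $w_k(t)$ converges weakly to zero for every $t$.

The bracket $[v,w]=\nabla_vw-\nabla_wv$ belongs to $\Xmu(M)$.
By \eqref{eq:linearized}, so does $\nabla q+2\nabla_wv$.
Thus $\nabla q$ is the $L^2$-orthogonal projection of $-2\nabla_wv$ onto the gradients.
Normalize $q$ to have mean zero.
By the Poincar\'e inequality, the linear map $w(t)\mapsto q(t)$ is bounded from $L^2$ to $H^1$, uniformly in $t$.
By Rellich's theorem it is compact as a map into $L^2$.
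The pressures $q_k$ therefore satisfy $\|q_k(t)\|_{L^2}\to0$ for every $t$, with a uniform bound.

Choose $\chi(t_1)\geq0$ equal to $1$ outside $N$ and to $0$ near $\Phi(x)$, and transport it backward by the flow of $v$.
Then $\chi\geq0$ at all times and $\chi(t_0)$ vanishes near $x$.
So $\chi(t_0)w_k(t_0)=0$ for large $k$.
By \eqref{eq:localenergy}, \eqref{eq:twosided}, Gr\"onwall's inequality and dominated convergence,
\[
\int_M\chi(t_1)|w_k(t_1)|^2\,\mu\leq C'\int_{t_0}^{t_1}\|q_k(t)\|_{L^2}\,dt\longrightarrow0 .
\]
This proves the first claim.
The second follows from it and the lower bound in \eqref{eq:twosided}.
\end{proof}

\end{document}
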